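\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{mathrsfs,amsmath,amssymb,amsfonts}

\title[Birationality criteria on 3-folds]{Birationality criteria for $\varphi_6$ and $\varphi_7$ on 3-folds of arbitrary geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\roundup}[1]{\lceil{#1}\rceil}
\newcommand{\eps}{\varepsilon}
\newcommand{\map}{\varphi}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Diff}{\operatorname{Diff}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{Rema}{\bf Remark}
\numberwithin{equation}{section}

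\begin{document}
\begin{abstract}
Let $X$ be a minimal 3-fold of general type, with no assumption on $p_g(X)$. We prove that $\map_m$ is birational for all $m\geq 7$ when $K_X^3>\frac13$, which is optimal, and that $\map_6$ is birational when $K_X^3\geq\frac58$. The main tool is a sharp numerical criterion for separating two points on a polarized 3-fold.
\end{abstract}
\maketitle

\section{\bf Introduction}
The ground field is $\bC$.

Let $X$ be a minimal projective 3-fold of general type and $\map_m$ its $m$-canonical map. For small $m$, the birationality of $\map_m$ has been studied under two kinds of hypotheses.

The first is $p_g(X)\geq 2$, so that $|K_X|$ provides a moving surface. Under this hypothesis M. Chen \cite[Theorem 1.1]{C14} proved, among other things:
\begin{itemize}
\item[$\diamond$] $\map_7$ is non-birational exactly when $p_g(X)=2$ and $X$ has a genus 2 curve family of canonical degree $\frac23$;
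\item[$\diamond$] $\map_6$ is birational when $K_X^3>6$.
\end{itemize}
Chen--Hu--Penegini \cite{CHP} later reduced the exceptions for $\map_6$ with $p_g=2$ to several numerical types and a list of 263 weighted baskets.

The second hypothesis is that $K_X^3$ be large. Todorov \cite{Tod} and Di Biagio \cite{DiB} gave explicit bounds. The smallest bound we know in the literature is due to Chen--Ding \cite{CD}: $\map_m$ is birational for all $m\geq5$ when $K_X^3\geq 86$.

We remove the hypothesis on $p_g$ from the criteria for $\map_6$ and $\map_7$, and find the exact volume bound for $\map_7$.

\begin{thm}\label{m1} Let $X$ be a minimal projective 3-fold of general type.
\begin{itemize}
\item[(1)] If $K_X^3>\frac13$, then $\map_m$ is birational for all $m\geq 7$.
\item[(2)] If $K_X^3\geq\frac58$, then $\map_6$ is birational.
\end{itemize}
\end{thm}

The constants should be compared with the following hypersurfaces (see \cite{Flt} for the notation).
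\medskip

\noindent{\bf Example A.} (1) A general $X_{16}\subset\bP(1,1,2,3,8)$ is terminal, with $K=\OO(1)$ and $K^3=\frac13$. No section of $7K$ involves the last variable, so $\map_7$ is non-birational. Thus Theorem \ref{m1}(1) is optimal.

(2) A general $X_{26}\subset\bP(1,2,3,5,13)$ is quasi-smooth. Its singularities are two terminal points, of types $\frac13(1,2,1)$ and $\frac15(2,3,3)$. Here $K=\OO(2)$, $K^3=\frac8{15}$, and $\map_6$ is non-birational for the same reason.

\begin{Rema} When $p_g(X)\geq 2$ one has $K_X^3\geq\frac13$ by \cite{MA}. So all the exceptions for $\map_7$ in \cite{C14} have volume exactly $\frac13$; such 3-folds are classified in \cite{CHJ}.
\end{Rema}

\begin{Rema} We do not obtain the optimal constant for $\map_6$. It lies between $\frac8{15}$ and $\frac58$, and we expect it to be $\frac8{15}$. The maps $\map_4$ and $\map_5$ are not treated here.
\end{Rema}

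Theorem \ref{m1} rests on the next criterion, which holds for any polarization.

\begin{thm}\label{m2} Let $Y$ be a normal projective 3-fold, $H$ an ample $\bQ$-Cartier $\bQ$-divisor, and $x_1,x_2$ distinct smooth points of $Y$. Let $d_1,d_2,d_3$ be positive numbers such that $(H^k\cdot Z)\geq d_k$ for every $k$-dimensional subvariety $Z$ through $x_1$ or $x_2$. Assume
$$n>\frac2{d_1}+\frac{d_1}{d_2}+\frac{d_2}{d_3}.$$
Then there is an effective $\bR$-Cartier $\bR$-divisor $D\equiv cH$ with $c<n$ which is klt at neither $x_1$ nor $x_2$, but is klt on a punctured neighborhood of one of them.
\end{thm}

The bound equals $4$ for a plane in $\bP^3$, where it cannot be lowered. Criteria of this kind go back to Ein--Lazarsfeld \cite{EL}, Kawamata \cite{Ka1} and Helmke \cite{Hel}.

There are two main points in the paper.
\begin{itemize}
\item[$\diamond$] Instead of cutting down lc centers one at a time, we minimize an exponential sum over bases and pairs of valuations, and follow the minimum as a parameter varies. Several ingredients come from K-stability: divisors of basis type \cite{FO,BJ}, bases adapted to two filtrations \cite{AZ}, exponential functionals on valuations \cite{HL}, and the convexity argument of Xu--Zhuang \cite{XZ}.
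\item[$\diamond$] Curves and surfaces of small canonical degree pass through non-Gorenstein points of $X$. These points contribute to adjunction, and this gives the bounds $d_1=\frac23$ and $d_2=\frac13$ when $K_X^3>\frac13$.
\end{itemize}

We write ``$\equiv$'' for numerical equivalence and $\{t\}$ for the fractional part of $t$. A divisor $D$ on $Y$ is called lc or klt when the pair $(Y,D)$ is.

\section{\bf Notation and lemmas}

\subsection{\bf The setting}\

A minimal 3-fold $X$ of general type is $\bQ$-factorial and terminal, with $K_X$ nef and big. Its singularities are isolated. A point of $X$ is {\it very general} if it avoids a certain countable union of proper closed subsets. We choose this union so that, near a very general point, $X$ is smooth and isomorphic to its canonical model, and so that every subvariety through such a point is of general type.

\subsection{\bf Valuations}\

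Let $x$ be a smooth point of a variety $Y$. A {\it valuation through $x$} is a quasi-monomial valuation $v$, possibly trivial, whose center contains $x$. Its log discrepancy is denoted by $A(v)$; see \cite{JM}. Suppose finitely many non-zero functions $f_i\in\OO_{Y,x}$ are given. Retracting $v$ to a log resolution of $\prod f_i$ keeps all $v(f_i)$ and does not increase $A(v)$. So only finitely many simplicial cones of valuations need to be considered.

The following is a finite form of the convexity argument in \cite{XZ}.

\begin{lem}\label{sum} Let $v,v'$ be valuations through $x$. There is a valuation $w$ through $x$ with $A(w)\leq A(v)+A(v')$ and $w(f_i)\geq v(f_i)+v'(f_i)$ for all $i$.
\end{lem}
\begin{proof} Discard the $f_i$ with $v(f_i)+v'(f_i)=0$; we may assume that some remain. Take rational numbers $0<c_i\leq v(f_i)+v'(f_i)$ and $t>A(v)+A(v')$. By compactness on a fixed log resolution, it suffices to find $w$ with $A(w)\leq t$ and $w(f_i)\geq c_i$.

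Choose an integer $k>0$ with all $k/c_i$ integral, and let $\mathfrak a$ be the ideal generated by the $f_i^{k/c_i}$. The summation formula for multiplier ideals \cite{Tak,JMi} gives
$$\mathcal J(\mathfrak a^{t/k})=\sum_{t_i\geq0,\ \sum t_i=t}\mathcal J\Big(\sum_i\frac{t_i}{c_i}\dv f_i\Big).$$
Each divisor $D$ on the right has $v(D)+v'(D)>A(v)+A(v')$, so it is not klt at $x$. Hence $\mathcal J(\mathfrak a^{t/k})\subset\mathfrak m_x$. Thus some prime divisor $E$ over $Y$, with center containing $x$, has $A(\ord_E)\leq\frac tk\ord_E\mathfrak a$. Take $w=k\ord_E/\ord_E\mathfrak a$.
\end{proof}

Fix $N>0$. It follows that
\begin{equation}\label{cone}
P_x:=\{(p_i)\mid p_i\leq v(f_i)-NA(v)\ \text{for all $i$, for some $v$ through $x$}\}
\end{equation}
is a convex polyhedral cone. Its polar cone $P_x^\circ=\{z\mid z\cdot P_x\leq0\}$ consists of $0$ and those $z\geq0$ for which $\sum z_i\dv f_i/(N\sum z_i)$ is lc at $x$.

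\subsection{\bf Subadjunction on a curve}\

We need Kawamata's subadjunction with an extra term coming from the singularities of $X$.

\begin{lem}\label{subadj} Let $C$ be a curve of geometric genus $g$ on a minimal 3-fold $X$. Let $q$ be the denominator of $(K_X\cdot C)$, and let $y$ be a smooth point of both $C$ and $X$. Let $D$ be an effective $\bQ$-divisor which is lc at the generic point of $C$ and has $C$ as an lc center. Then
$$((K_X+D)\cdot C)\geq 2g-2+\Big(1-\frac1q\Big)+(\mult_yD-2).$$
\end{lem}
\begin{proof} The inequality passes to limits. So by tie-breaking we may assume that, near the generic point of $C$, there is exactly one lc place $E$, and that its center is $C$. Take a log resolution $\pi:W\to X$ dominating the blow-up of $y$, and write $K_W+E+\Delta=\pi^*(K_X+D)$. Let $\psi:E\to\tilde C$ be the map to the normalization of $C$. For $P\in\tilde C$, let $1-b_P$ be the lc threshold of $\psi^*P$ with respect to $(E,\Delta|_E)$ over $P$.

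Let $G$ be a $\bQ$-divisor whose support does not contain $C$, and write $G|_{\tilde C}=\sum g_PP$. We may assume that $\pi$ also resolves $G$. Relative Kawamata--Viehweg vanishing shows that
\begin{equation}\label{lift}
\pi_*\OO_W(\roundup{\pi^*G-\Delta})\longrightarrow\pi_*\OO_E(\roundup{\pi^*G-\Delta}|_E)
\end{equation}
is surjective. With $G=0$ we see that $\psi_*\OO_E(\roundup{-\Delta}|_E)$ has rank one. Hence Kawamata's positivity theorem \cite[Theorem 2]{Ka2} applies, and gives
$$((K_X+D)\cdot C)\geq2g-2+\sum_Pb_P.$$

By the definition of $b_P$, the target of (\ref{lift}) is the direct image of $\OO_{\tilde C}(\sum\roundup{g_P-b_P}P)$. If $G$ is integral, the source lies in $\OO_X(G)$. So $\roundup{g_P-b_P}\leq\lfloor g_P\rfloor$, that is, $b_P\geq\{g_P\}$. Take $G\sim jK_X$ with $\{j(K_X\cdot C)\}=1-\frac1q$. Since $g_y$ is an integer, we get $\sum_{P\neq y}b_P\geq1-\frac1q$.

Next take $G=-\theta T$, where $T$ is a general hyperplane section through $y$ and $\theta\geq0$ makes $k:=\theta+\mult_yD-2$ an integer. Sections of the source of (\ref{lift}) vanish to order at least $k$ at $y$. Hence $\lfloor\theta+b_y\rfloor\geq k$, so $b_y\geq\mult_yD-2$.
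\end{proof}

\section{\bf Proof of Theorem \ref{m2}}

\subsection{\bf A minimum problem}\

After rescaling we may assume that $H$ is very ample. Put $V=H^3$ and $R_m=H^0(Y,mH)$. Set $\alpha=d_2/d_3$, $\beta=d_1/d_2$ and $\gamma=n-\alpha-\beta$. By hypothesis $\delta:=\log(\gamma d_1/2)$ is positive, and $d_2=2e^\delta/(\beta\gamma)$.

Call an effective $\bR$-Cartier $\bR$-divisor $D$ {\it separating} if
\begin{itemize}
\item[(a)] $D$ is lc on a punctured neighborhood of $x_1$ or of $x_2$;
\item[(b)] for each $k=1,2$, either $D$ is not lc at $x_k$, or $w(D)\geq A(w)$ for some valuation $w$ with center $\{x_k\}$.
\end{itemize}
Given such a $D$, add a small multiple of a general member of $|2H|$ through $x_1$ and $x_2$. The sum still satisfies (a), and it is lc at neither point. Multiplying by $1-\eps$ gives the singularities required in the theorem. Arguing by contradiction, we therefore assume:
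\begin{equation}\label{hyp}
\text{every separating divisor $D\equiv cH$ has $c\geq n$.}
\end{equation}

Fix integers $M\gg N\gg0$. For valuations $v_1$ through $x_1$ and $v_2$ through $x_2$, put
$$u(s):=\min_{j=1,2}\big(v_j(s)-NA(v_j)\big).$$
Let $(s_i)$ be a union of bases of $R_0,\dots,R_M$, with $s_i\in R_{m_i}$. For $\lambda>0$ define
$$Z(\lambda):=\min_{(s_i),\,v_1,\,v_2}\ \sum_ie^{-\lambda m_i/N-u(s_i)},\qquad\Phi(\lambda):=\log\frac{\lambda Z(\lambda)}{N^4}.$$

The minimum exists. Indeed, the term coming from $R_0$ is $e^{N\max A(v_j)}$, so for fixed bases we minimize over a compact set of valuations. The resulting value depends only on the cones $P_{x_1},P_{x_2}$ of (\ref{cone}) attached to $(s_i)$. By stratifying the variety of all bases and taking log resolutions in families, we see that only finitely many such cones occur.

For given $v_1,v_2$, the sum is smallest for bases adapted to the filtration by $u$. The function $\Phi$ is locally Lipschitz. Wherever it is differentiable, each minimizer satisfies
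\begin{equation}\label{env}
\Phi'(\lambda)=\frac1\lambda-\sum_iz_i\frac{m_i}N,\qquad\text{where}\quad z_i:=\frac{e^{-\lambda m_i/N-u(s_i)}}{Z(\lambda)}.
\end{equation}

We shall compare $\Phi$ with
$$\Psi(\lambda):=\begin{cases}\log2+3-n\lambda,&\lambda\leq1/\gamma,\\ \log2+2-(\alpha+\beta)\lambda-\log(\gamma\lambda),&\lambda\geq1/\gamma.\end{cases}$$
Note that $\Psi'(\lambda)=-\min\{n,\ n-\gamma+\frac1\lambda\}$. Fix $0<\lambda_0<1/\gamma$ with $n\lambda_0<\delta/4$. Fix $\lambda_1>\max\{\lambda_0,4V\}$ with
\begin{equation}\label{end}
\Psi(\lambda_1)+\delta<-\log2-3\log\lambda_1.
\end{equation}
From now on $\lambda\in[\lambda_0,\lambda_1]$. The symbol $o(1)$ refers to $N\to\infty$, with $M$ sufficiently large compared with $N$. It is always uniform in $\lambda$ and in the minimizer.

\subsection{\bf Estimates for $\Phi$}\

\begin{claim}\label{c1} We have $\Phi\leq\log2+3+o(1)$ and $\Phi(\lambda_1)>\Psi(\lambda_1)+\delta$. At a minimizer, the numbers $NA(v_j)$ are uniformly bounded.
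\end{claim}
\begin{proof} Test with $v_j=\frac1N\ord_{x_j}$. In an adapted basis of $R_m$, at most $2\binom{k+2}2$ elements have $u=\frac kN-3$. Hence
$$Z\leq2e^3(1-e^{-1/N})^{-3}(1-e^{-\lambda/N})^{-1},$$
which is the upper bound.

Now take a minimizer and put $b=NA(v_j)$. For $0\neq s\in R_m$ we have $v_j(s)\leq A(v_j)\mult_{x_j}(s)\leq bVm/N$. Since $\dim R_m\geq\binom{m+3}3$,
$$Z\geq e^b\sum_{m\leq M}\binom{m+3}3e^{-(\lambda+bV)m/N}\geq\frac{N^4e^b}{2(\lambda+bV)^4}.$$
So $b$ is bounded. For $\lambda\geq4V$ the right side increases with $b$. Thus $\Phi(\lambda_1)\geq-\log2-3\log\lambda_1$, and (\ref{end}) applies.
\end{proof}

\begin{claim}\label{c2} If some $v_j$ in a minimizer is trivial or is centered on a surface, then $\Phi(\lambda)\geq\Psi(\lambda)+\delta-o(1)$.
\end{claim}
\begin{proof} We have $v_j=\frac bN\ord_S$, where $S$ is a surface through $x_j$ and $b\geq0$ is bounded. Put $d=(H^2\cdot S)$. On a resolution of $Y$, Fujita approximation and the Khovanskii--Teissier inequality give
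$$\vol(mH-kS)\leq V(m-kd/V)_+^3,$$
where $t_+=\max\{t,0\}$. Let $\Sigma$ be the Okounkov body of $H$ for a fixed flag \cite{LM}. The valuation vectors of the sections $s\in R_m$ with $\ord_Ss\geq k$ lie in a convex subset of $m\Sigma$ of volume at most $\frac16\vol(mH-kS)$. Counting lattice points, we get
$$\dim\{s\in R_m\mid\ord_Ss\geq k\}\leq\frac V6(m-kd/V)_+^3+O((m+1)^2),$$
uniformly in $S$ and $k$. Therefore
$$\sum_{m_i=m}e^{-v_j(s_i)}\geq\frac V6\Big(m^3-\int_0^\infty be^{-bt}(m-Ntd/V)_+^3\,dt\Big)-O((m+1)^2).$$
Multiply by $e^{b-\lambda m/N}$ and sum over $m$. Since $-u\geq b-v_j$, this gives
$$e^\Phi+o(1)\geq\frac{e^bV}{\lambda^3}\Big(1-\frac b{b+\lambda d/V}\Big)=\frac{e^b}{\lambda^2(b/d+\lambda/V)}\geq\frac{d_2e^b}{\lambda^2(b+\alpha\lambda)}.$$
As $e^t\geq et$, the last term is at least $d_2e^{1-\alpha\lambda}/\lambda^2$. Hence
$$\Phi+o(1)\geq\delta+\log2+1-\alpha\lambda-\log(\beta\lambda)-\log(\gamma\lambda).$$
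The right side is at least $\Psi+\delta$, because $-\log t\geq1-t$.
\end{proof}

\subsection{\bf The derivative of $\Phi$}\

\begin{claim}\label{c3} Suppose that $\Phi$ is differentiable at $\lambda$ and that, in a minimizer, the center $Z_j$ of each $v_j$ is a point or a curve. Then $\Phi'(\lambda)\leq\Psi'(\lambda)+o(1)$.
\end{claim}
\begin{proof} Put $\eta=1/\lambda$.
\medskip

{\bf Step 1. Two auxiliary sections.} Fix $h_0\in R_1$ vanishing at neither $x_1$ nor $x_2$. Whenever $Z_j$ is a curve with a smooth branch at $x_j$, choose one such branch $B_j$.

A general hyperplane section of a curve of degree at least $d_1$ imposes at least $\min\{d_1,k+1\}$ conditions on $R_k$. So the restriction of $R_\ell$ to that curve has rank at least $\sum_{k=0}^\ell\min\{d_1,k+1\}$. Since $d_1>2/\gamma$, we can fix $\ell$, depending only on $d_1$ and $\gamma$, such that this sum exceeds $2r$, where $r:=\roundup{\ell/\gamma}$. Hence there is $h\in R_\ell$ such that, for $j=1,2$:
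\begin{itemize}
\item[$\diamond$] if $Z_j$ is a point, then $h(x_j)=0$;
\item[$\diamond$] if $Z_j$ is a curve, then $h|_{Z_j}\neq0$, and $\ord_{x_j}(h|_{B_j})\geq r$ when $B_j$ exists.
\end{itemize}
\medskip

{\bf Step 2. The choice of bases.} Let $G=\bigoplus G_{m,p}$, where
$$G_{m,p}=\{s\in R_m\mid u(s)\geq p\}/\{s\in R_m\mid u(s)>p\}.$$
Define $G_j$ in the same way with $v_j-NA(v_j)$ in place of $u$. Then $G$ embeds in $G_1\oplus G_2$. Multiplication by $h_0$ is injective on each $G_j$. Multiplication by $h$ is zero on $G_j$ if $Z_j$ is a point, and injective if $Z_j$ is a curve. So its kernel $I\subset G$ satisfies $I\cap hG=0$.

For a bigraded subspace $G'\subset G$ put
$$|G'|:=\frac1{Z(\lambda)}\sum_{m\leq M}\sum_pe^{-\lambda m/N-p}\dim G'_{m,p},$$
so that $|G|=1$. Since $u\geq u(1)$, the degrees $m>M/2$ contribute at most $\sum_{m>M/2}e^{-\lambda_0m/N}\dim R_m$. Thus the truncation at $M$ is negligible. As $h^k$ identifies $G/I$ with $h^kG$ for $k\geq1$, summing geometric series gives
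\begin{equation}\label{geo}
\begin{gathered}
|hG|=1-|I|+o(1),\qquad\frac\ell N\sum_{k\geq1}|h^kG|=\eta(1-|I|)+o(1),\\
\frac1N\sum_{a\geq1}|h_0^aG'|=\eta|G'|+o(1).
\end{gathered}
\end{equation}

Any two flags in a vector space have a common adapted basis. Apply this in $R_m$ to the flag $(h_0^aR_{m-a})_a$ and to the $u$-flag refined by the subspaces $h^kG$. Keep the elements whose classes lie in $hG$, and call them {\it of type 1}. Do the same with the $u$-flag refined by $I$. Keep the elements whose classes lie in $I$, and call them {\it of type 2}. Complete these to a $u$-adapted basis by elements {\it of type 3}. With these bases we still have a minimizer.

Let $a_i$ be the largest integer with $h_0^{a_i}\mid s_i$. For $s_i$ of type 1, let $k_i$ be the largest integer such that the class of $s_i$ lies in $h^{k_i}G$. For the other types put $k_i=0$. Both $hG$ and $I$ are stable under $h_0$. So (\ref{geo}) gives
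\begin{equation}\label{means}
\begin{gathered}
\sum_iz_i\frac{a_i}N\geq\eta-o(1),\qquad\sum_iz_i\frac{\ell k_i}N=\eta(1-|I|)+o(1),\\
\sum_{\text{type 3}}z_i=o(1).
\end{gathered}
\end{equation}
\medskip

{\bf Step 3. The first order condition.} The vector $p=(u(s_i))$ minimizes $\sum e^{-\lambda m_i/N-p_i}$ on the convex cone $P_{x_1}\cap P_{x_2}$. Hence $z\cdot p=0$ and
$$z\in(P_{x_1}\cap P_{x_2})^\circ=P_{x_1}^\circ+P_{x_2}^\circ.$$
Write $z=z^1+z^2$ accordingly. Both $z^j\cdot p$ are non-positive, so both vanish. Put $\rho_j=\sum_iz_i^j$, so that $\rho_1+\rho_2=1$. For each $j$ with $\rho_j>0$ define
$$D_j=\frac{\sum_iz_i^j\dv s_i}{N\rho_j},\qquad c_j=\frac{\sum_iz_i^j(m_i-a_i)}{N\rho_j},\qquad\kappa_j=\frac{\sum_iz_i^jk_i}{N\rho_j}.$$
Then $D_j$ is lc at $x_j$. After removing a multiple of $\dv h_0$, which changes nothing near $x_1$ and $x_2$, it is an effective divisor numerically equivalent to $c_jH$.

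From $z^j\cdot p=0$ we get
\begin{equation}\label{place}
v_k(D_j)\geq A(v_k)\qquad(k=1,2).
\end{equation}
If $D_j$ is lc at $x_k$, for instance if $k=j$, then equality holds. In that case $Z_k$ is an lc center of $D_j$, and every $s_i$ with $z_i^j>0$ has a class with non-zero image in $G_k$. Moreover lc centers are seminormal \cite[Theorem 9.1]{Fuj}, so $B_k$ then exists if $Z_k$ is a curve.
\medskip

{\bf Step 4. If $Z_j$ is a point, then $\kappa_j=0$ and $\rho_jc_j\geq\rho_jn-o(1)$.} Elements of type 1 have zero image in $G_j$, so $\kappa_j=0$. Let $k$ be the other index. If $Z_k$ is a point, or if $D_j$ is not lc at $x_k$, then $D_j$ is separating by (\ref{place}). Thus $c_j\geq n$ by (\ref{hyp}). Otherwise each $s_i$ with $z_i^j>0$ has non-zero image in both $G_1$ and $G_2$, and so is of type 3. Then $\rho_j=o(1)$ by (\ref{means}).
\medskip

{\bf Step 5. If $Z_j$ is a curve, then $c_j\geq n-\gamma+\ell\kappa_j$.} For $\nu\gg0$, let $g\in R_{\nu\ell}$ be a general section vanishing on those $Z_k$ which are curves. Put $\Theta=\frac1\nu\dv(h^\nu+g)\equiv\ell H$. The divisor $\nu\Theta$ is general in a linear system with finite base locus. So for $0\leq\theta\leq1$, the divisor $D_j+\theta\Theta$ is lc on a punctured neighborhood of $x_j$.

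Let $k$ be an index for which $B_k$ exists. Pass to an \'etale neighborhood of $x_k$ in which $B_k$ is a smooth curve, with ideal $\mathfrak b$. Extend $v_k$ to a valuation centered on $B_k$. Log discrepancies are unchanged by this. Let $t$ be a local function which restricts to a parameter on $B_k$ at $x_k$. By the definition of $k_i$,
$$s_i=h^{k_i}s_i'+s_i'',\qquad u(s_i')\geq u(s_i),\qquad u(s_i'')>u(s_i).$$
Apply Lemma \ref{sum} to $v_k$ and $\eps\ord_{\{t=0\}}$. We get $w$ with $A(w)\leq A(v_k)+\eps$ and $w(t)\geq\eps$, and with $w\geq v_k$ on all $s_i'$, $s_i''$ and on generators of $\mathfrak b$. The center of $w$ is $\{x_k\}$.

We have $h\in\mathfrak b+(t^r)$ and $g\in\mathfrak b$. So for small $\eps>0$,
$$w(\Theta)\geq r\eps,\qquad w(s_i)\geq u(s_i)+NA(v_k)+k_ir\eps.$$
Using $z^j\cdot p=0$, we obtain
\begin{equation}\label{cut}
A(w)-w(D_j+\theta\Theta)\leq\eps\big(1-r(\kappa_j+\theta)\big).
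\end{equation}

Taking $k=j$ and $\theta=0$ shows that $\kappa_j\leq1/r$. Now take $\theta=1/r-\kappa_j$. Then $D_j+\theta\Theta$ is separating. Indeed, condition (b) at $x_k$ follows from (\ref{place}) if $Z_k$ is a point, and from (\ref{cut}) if $B_k$ exists. In the remaining case $D_j$ is not lc at $x_k$, by Step 3. So (\ref{hyp}) gives $c_j+\ell/r-\ell\kappa_j\geq n$. Since $\ell/r\leq\gamma$, Step 5 follows.
\medskip

{\bf Step 6. Summation.} Let $\rho$ be the sum of those $\rho_j$ for which $Z_j$ is a curve. For such $j$, the vector $z^j$ vanishes on elements of type 2. Hence $\rho\leq1-|I|$. Steps 4 and 5, together with (\ref{means}), give
$$\sum_iz_i\frac{m_i}N\geq\eta+\sum_j\rho_jc_j-o(1)\geq\eta+(1-\rho)n+\rho(n-\gamma+\eta)-o(1).$$
The claim now follows from (\ref{env}).
\end{proof}

\subsection{\bf End of the proof}\

Take $N$ large. By Claim \ref{c1}, the function $\Phi-\Psi$ is less than $\delta/4$ at $\lambda_0$ and greater than $\delta$ at $\lambda_1$. Let $\lambda_2$ be the first point where it equals $\delta/2$. By Claim \ref{c2}, the centers of all minimizers on $[\lambda_0,\lambda_2]$ are points or curves. By Claim \ref{c3}, $(\Phi-\Psi)'\leq o(1)$ almost everywhere on this interval. Integration gives $\delta/4\leq o(1)$, which is absurd. So (\ref{hyp}) is false, and Theorem \ref{m2} is proved. \qed

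\section{\bf Proof of Theorem \ref{m1}}

In this section $X$ is a minimal 3-fold of general type and $V=K_X^3$.

\subsection{\bf Canonical degrees of surfaces}\

\begin{claim}\label{surf} Let $S\subset X$ be a surface through a very general point, and put $d=(K_X^2\cdot S)$. Then
\begin{equation}\label{sineq}
d+\frac{d^2}V\geq\min\Big\{1,\ \sqrt{\frac{4d}3}\Big\}.
\end{equation}
In particular, $d>\frac13$ if $V>\frac13$, and $d>\frac9{20}$ if $V\geq\frac58$.
\end{claim}
\begin{proof} Let $T$ be the minimal resolution of the normalization of $S$, and $f:T\to X$ the natural map. Let $\sigma:T\to T_0$ be the contraction onto the minimal model. The divisor $L=f^*K_X$ is nef, with $L^2=d>0$. By adjunction and the negativity lemma, $f^*(K_X+S)=K_T+B$ with $B\geq0$. The Hodge index theorem gives $(K_X\cdot S^2)\leq d^2/V$. Hence
$$d+d^2/V\geq(L\cdot(K_T+B)).$$

Suppose first that $\sigma^*K_{T_0}$ has degree zero on every curve contracted by $f$. As $K_X$ is Cartier outside a finite set, $L$ is an integral divisor plus a rational combination of such curves. So $(L\cdot\sigma^*K_{T_0})$ is a positive integer, and $(L\cdot(K_T+B))\geq1$.

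Otherwise $f$ contracts a curve $\Gamma$ with $k:=(\sigma^*K_{T_0}\cdot\Gamma)\geq1$. We have $(B\cdot\Gamma)=-(K_T\cdot\Gamma)\leq-1$ and $0<-\Gamma^2\leq(K_T\cdot\Gamma)+2$. It follows that $B\geq\frac13\Gamma$.

The curve $\Gamma_0=\sigma(\Gamma)$ satisfies $-k-2\leq\Gamma_0^2\leq k^2$. So $Q:=K_{T_0}+\frac1{3k}\Gamma_0$ is nef, and $Q^2\geq(K_{T_0}\cdot Q)\geq\frac43$. Also $2p_a(\Gamma_0)\leq k^2+k+2$, so $\Gamma_0$ has multiplicity at most $k+1\leq3k$ at each point. Therefore
$$K_T+B\geq K_T+\tfrac1{3k}\Gamma\geq\sigma^*Q.$$
Thus $(L\cdot(K_T+B))\geq\sqrt{L^2Q^2}\geq\sqrt{4d/3}$, and (\ref{sineq}) is proved.

If $V>\frac13$ and $d\leq\frac13$, then $1+d/V<2$. If $V\geq\frac58$ and $d\leq\frac9{20}$, then $1+d/V\leq\frac{43}{25}$. In both cases $d(1+d/V)<1$ and $d(1+d/V)^2<\frac43$, contrary to (\ref{sineq}).
\end{proof}

\subsection{\bf Canonical degrees of curves}\

\begin{claim}\label{curve} Let $C\subset X$ be a curve through a very general point, and put $\xi=(K_X\cdot C)$. Then $\xi\geq\frac23$ if $V>\frac13$, and $\xi\geq\frac45$ if $V\geq\frac58$.
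\end{claim}
\begin{proof} Suppose that one of the two assertions fails. Put $\tau=\frac23$ for the first and $\tau=\frac{100}{117}$ for the second. Then $0<\xi<\tau<1$ and $\tau^3<V$. Write $\xi=p/q$ in lowest terms, so that $\xi\leq1-\frac1q$. The geometric genus $g$ of $C$ is at least 2.

Pick a smooth point $y$ of both $C$ and $X$. Some effective $\bQ$-divisor numerically equivalent to $K_X$ has multiplicity greater than $\tau$ at $y$. Hence one of its components $S$, with $\mu:=\mult_yS\geq1$, satisfies
\begin{equation}\label{small}
(S\cdot C)<\mu\xi/\tau<\mu.
\end{equation}
In particular $C\subset S$.

Assume that $S$ is singular along $C$. Let $c$ be its lc threshold at the generic point of $C$. Then $C$ is an lc center of $cS$, and Lemma \ref{subadj} gives $\xi+c(S\cdot C)\geq1-\frac1q+c\mu$. This contradicts (\ref{small}). So $S$ is smooth at the generic point of $C$.

We may thus regard $C$ as a curve on the normalization $\bar S$, where we use Mumford's intersection numbers. Write $(K_X+S)|_{\bar S}=K_{\bar S}+\Delta$, with $\Delta$ the conductor. Adjunction reads
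$$\xi+(S\cdot C)+C^2=2g-2+\deg\Diff(\Delta).$$
Recall the following facts \cite[\S3.3]{Kol}. The different is effective. Over a point where $(\bar S,C)$ is not plt, it has degree at least 1. A plt point is a cyclic quotient singularity, of some order $r\geq1$, and there the degree is at least $1-\frac1r$.

The points over the singular locus of $X$ contribute at least $1-\frac1q$ in total. Indeed, if the total is less than 1, then all of them are plt and at most one has $r>1$; this $r$ is then divisible by $q$. The point $y$ contributes at least $e(\mu)$, where
$$e(1)=0,\qquad e(2)=\tfrac12,\qquad e(\mu)=\mu-2\quad(\mu\geq3).$$
For $\mu=2$, this holds because the point over $y$ either is singular on $\bar S$ or lies on $\Delta$. For $\mu\geq3$, blow up $y$. The exceptional divisor meets the strict transform of $C$, and has coefficient $\mu-2$ in the crepant pull-back of $(X,S)$.

Put $a=(S\cdot C)/\xi$ and $b=C^2/\xi$. Adjunction, the Hodge index theorem and (\ref{small}) give
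\begin{equation}\label{ab}
a+b\geq\frac{3q-1}p-1+\frac{e(\mu)}\xi,\qquad b\leq\frac\xi{(K_X^2\cdot S)},\qquad a<\frac\mu\tau.
\end{equation}
We also have
\begin{equation}\label{prod}
ab\leq\xi/V\qquad\text{if }a>0.
\end{equation}
To see this, assume $b>0$. Write a member of $|mK_X|$ as $t_1S+D$ with $S\not\subset D$, and write $D|_{\bar S}=t_2C+D'$ with $C\not\subset D'$. The order $t_3$ of $D'|_C$ at a fixed general point $y'\in C$ is at most $(D'\cdot C)=\xi(m-at_1-bt_2)$. So the Okounkov body of $K_X$ for the flag $(S,C,y')$ lies in a simplex of volume $\xi/(6ab)$. This body has volume $V/6$ by \cite{LM}, which proves (\ref{prod}).
\medskip

{\bf a.} Assume $V>\frac13$ and $\xi<\frac23$. Then $2q\geq3p+1$. By (\ref{ab}) and Claim \ref{surf},
$$a+b>\tfrac72+\tfrac32e(\mu),\qquad b<2,\qquad a<\tfrac32\mu.$$
So $a>\frac32$ and $\mu\geq2$. By (\ref{prod}),
$$a+b<a+\frac2a<\frac{3\mu}2+\frac4{3\mu}.$$
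For $\mu=2$ the right side is $\frac{11}3<\frac{17}4$. For $\mu\geq3$ it is less than $\frac{3\mu}2+\frac12$. Both contradict the lower bound for $a+b$.
\medskip

{\bf b.} Assume $V\geq\frac58$ and $\xi<\frac45$. Then $\frac{3q-1}p-1\geq\frac83$: use $4q\geq5p+1$ if $p\geq3$, and $q\geq p+1$ if $p\leq2$. By (\ref{ab}) and Claim \ref{surf},
$$a+b\geq\tfrac83+\tfrac54e(\mu),\qquad b<\tfrac{16}9,\qquad a<1.17\mu.$$
So $a>\frac89$, and (\ref{prod}) gives $b<1.28/a$. By convexity of $a+1.28/a$,
$$a+b<\max\{2.33,\ 1.17\mu+1.1/\mu\}.$$
The right side is $2.33$ for $\mu=1$ and $2.89$ for $\mu=2$. For $\mu\geq3$ it is less than $\frac54\mu+\frac16$. In each case it is smaller than $\frac83+\frac54e(\mu)$, a contradiction.
\end{proof}

\subsection{\bf Birationality of $\map_6$ and $\map_7$}\

Let $Y$ be the canonical model of $X$, put $H=K_Y$, and let $x_1,x_2$ be distinct very general points. We apply Theorem \ref{m2} with $n=m-1$, using Claims \ref{surf} and \ref{curve}.

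If $V>\frac13$, take $(d_1,d_2,d_3)=(\frac23,\frac13,V)$. The bound in Theorem \ref{m2} is $3+2+\frac1{3V}<6$, so any $m\geq7$ is allowed.

If $V\geq\frac58$, take $(d_1,d_2,d_3)=(\frac45,\frac9{20},\frac58)$. The bound is $\frac52+\frac{16}9+\frac{18}{25}=\frac{2249}{450}<5$, so $m=6$ is allowed.

In either case we get $D\equiv cK_Y$ with $c<m-1$, which is klt at neither point and is klt on a punctured neighborhood of, say, $x_1$. Let $\pi:W\to Y$ be a resolution which is an isomorphism over the smooth locus. Put
$$L=\roundup{(m-1)\pi^*K_Y},\qquad D_W=\pi^*D+L-(m-1)\pi^*K_Y.$$
Since $L-D_W$ is nef and big, Nadel vanishing gives
$$H^1(W,\OO_W(K_W+L)\otimes\mathcal J(D_W))=0.$$
The subscheme defined by $\mathcal J(D_W)$ contains $x_2$ and has $x_1$ as an isolated point. So some section of $K_W+L$ vanishes at $x_2$ but not at $x_1$. As $Y$ is canonical, $K_W+L\leq mK_W$. Hence $\map_m$ separates any two very general points, and is birational. This proves Theorem \ref{m1}. \qed

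\end{document}
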